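# The classification of complete Kähler manifolds with nonnegative bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete Kähler manifold with nonnegative holomorphic bisectional curvature is biholomorphic to a complete locally symmetric Kähler manifold of nonnegative curvature. There is no assumption on curvature bounds, volume growth or topology. The main step is a uniformization by $\mathbb C^m$ that linearizes the full group of holomorphic isometries.

## 1. Introduction

Manifolds are connected, and BK denotes holomorphic bisectional curvature. Yau [Y, p. 622] conjectured that a complete noncompact Kähler manifold with $\mathrm{BK}>0$ is biholomorphic to $\mathbb C^n$. He also conjectured that under $\mathrm{BK}\ge0$ it is a vector bundle over a compact Hermitian symmetric space. The best previous results I know are these.

* Mok [M] classified the compact manifolds with $\mathrm{BK}\ge0$.
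* Chau–Tam [CT] showed that bounded $\mathrm{BK}\ge 0$ with uniform linear average decay gives a covering by a pseudoconvex domain in $\mathbb C^n$.
* Liu [L2] obtained $\mathbb C^n$ from $\mathrm{BK}\ge0$ and maximal volume growth; see also Lee–Tam [LT].
* Datar–Pingali–Seshadri [DPS] settled surfaces of positive sectional curvature. A 2026 preprint of OpenAI [O] proves Yau's first conjecture, with $\mathrm{BK}>0$ everywhere, in all dimensions.
* For general $\mathrm{BK}\ge0$, Ni–Tam [NT] split the universal cover into a compact factor and a factor carrying a strictly plurisubharmonic (psh) function. They did not determine the complex structure of the latter.

We settle the nonnegative case. Let $M$ be complete Kähler with $\mathrm{BK}\ge0$. Write the de Rham decomposition of its universal cover as
$$\widetilde M=\mathbb C^k\times N\times W,$$
where $N$ collects the compact irreducible factors and $W$ the nonflat noncompact ones. By [M], $N$ is biholomorphic to a compact Hermitian symmetric space.

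**Theorem 1.** *There is a biholomorphism $W\to\mathbb C^m$ that conjugates all holomorphic isometries of $W$ into $U(m)$. Hence $M$ is biholomorphic to a flat unitary vector bundle over a totally geodesic complex submanifold $(\mathbb C^k\times N)/\pi_1(M)$.*

*A complex manifold admits a complete Kähler metric with $\mathrm{BK}\ge0$ if and only if it admits a complete locally symmetric Kähler metric of nonnegative sectional curvature.*

**Corollary 2.**

1. *$\widetilde M$ is biholomorphic to $\mathbb C^{k+m}\times N$.*
2. *If $\mathrm{Ric}>0$ at one point, then $M\cong\mathbb C^m\times N$. If $M$ is noncompact and $\mathrm{BK}>0$ at one point, then $M\cong\mathbb C^n$.*
3. *$M$ is diffeomorphic to a vector bundle over a closed manifold, and $\pi_1(M)$ is finitely generated and virtually abelian.*

This is Yau's second conjecture, with the modification forced by flat examples such as $\mathbb C^*$. Equivariance is needed to treat $\pi_1(M)\neq1$, and it is new even for $\mathrm{BK}>0$. It does not follow from $W\cong\mathbb C^m$, since compact groups can act non-linearizably on $\mathbb C^m$ [DK].

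**Theorem 3.** *If $N$ is a point, there is a unique Kähler–Ricci flow of complete metrics with $\mathrm{BK}\ge0$ starting from the given metric. It exists for all $t\ge0$.*

Earlier existence results assume bounded curvature [Sh], noncollapsing [LT], or strict positivity [O].

**Credit.** The shrinking charts come from [CT]. The following ideas appear in [O]: proving positivity of the flow with holomorphic discs and ellipsoids, deducing completeness from the Harnack inequality, comparing contraction rates in the volume clock, and obtaining surjectivity from a degree bound. We use no result of [O]. Our implementation uses Kähler approximating flows (§3) and Stein deformations of $T^*M$ (§4). The main new ingredient is the equivariant normal form of §7.

**Conventions.** We write $dd^c=i\partial\bar\partial$, $\Delta=\operatorname{tr}_g dd^c$ and $S=\operatorname{tr}_g\mathrm{Ric}$. The flow is $\partial_tg=-\mathrm{Ric}$. Hermitian forms are identified with $(1,1)$-forms, and $\operatorname{av}$ denotes an average. We freely use the standard consequences of $\mathrm{Ric}\ge0$: volume comparison, mean value and weak Harnack inequalities, and gradient and heat kernel estimates.

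## 2. An approximate Ricci potential

In §§2–5, $(M^n,g_0)$ is complete and noncompact, has $\mathrm{BK}\ge0$, and carries a smooth strictly psh function $\rho$ with bounded gradient. Such a $\rho$ exists if $M$ is simply connected without compact factor [NT, Theorem 0.4(i)]. Fix $p\in M$, and put $r=d_{g_0}(p,\cdot)$ and $B_R=\{r<R\}$.

**Lemma 2.1.** *There is $b\ge2$ such that for each $R\ge1$ there is a smooth $\phi_R:M\to[0,1]$, equal to $1$ on $B_R$ and supported in $B_{bR}$, with $R|d\phi_R|+R^2|dd^c\phi_R|\le C$.*

*Proof.* Let $H$ be the heat kernel with pole $p$ at time $R^2$, multiplied by $\operatorname{vol}B_R$. For suitable $b$, we have $H\ge2c$ on $B_R$, $H\le c$ off $B_{bR/2}$, and $H+R^2|\Delta H|\le C$ on $B_{bR}$.

Cao–Ni [CN] proved $dd^c\log H\ge-R^{-2}g_0$ under $\mathrm{BK}\ge0$. Thus $dd^cH+R^{-2}Hg_0\ge i\partial H\wedge\bar\partial H/H\ge 0$. The trace bound now controls $dH$ and $dd^cH$. Take $\phi_R$ to be a function of $H$. ∎

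**Lemma 2.2.** *For each $L\ge1$ there is a smooth $f\ge0$ such that $\theta=\mathrm{Ric}(g_0)+dd^cf$ satisfies*
$$|\theta|\le \frac C{L+r},\qquad f(p)\le CL,\qquad \operatorname{av}_{B_R}f\le CR\quad(R\ge L),$$
*with $C$ independent of $L$.*

*Proof.* Apply Hörmander's estimate with weight a large multiple of $\rho$ plus a cut-off logarithmic pole at $p$. This gives a holomorphic $n$-form $\Omega$ with $\Omega(p)\ne0$ and $\int|\Omega|^2e^{-C\rho}<\infty$. Put $\ell=\log|\Omega|^2$, so that $dd^c\ell=\mathrm{Ric}(g_0)+Z$ with $Z$ a closed positive current.

The mean value inequality gives $\ell\le C(1+r)$. The weak Harnack inequality for $CR-\ell$ gives $\operatorname{av}_{B_R}|\ell|\le CR$. Testing $\Delta\ell$ against $\phi_R$ bounds the mass of $Z$ in $B_R$ by $C\operatorname{vol}(B_R)/R$.

Solve $\Delta f_R=-S(g_0)$ with zero boundary values on a smooth domain between $B_{2bR}$ and $B_{3bR}$. The maximum principle gives $0\le f_R\le CR-\ell$. The form $\alpha=\mathrm{Ric}(g_0)+dd^cf_R$ is closed and trace-free, hence harmonic. By Bochner's formula $|\alpha|^2$ is subharmonic.

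If $n=1$, then $\alpha=0$. Otherwise $|\alpha|^2g_0^n=-c\,\alpha^2\wedge g_0^{n-2}$. Put $m=\sup\phi_R^{2n+2}|\alpha|$. Substitute $\alpha=dd^c(\ell+f_R)-Z$ in one factor and integrate by parts to get
$$\int\phi_R^{2n+4}|\alpha|^2\le Cm\operatorname{vol}(B_R)/R.$$
The mean value inequality on the balls $B(x,cR\phi_R(x))$ gives $m^2\le Cm/R$. So $|\alpha|\le C/R$ on $B_R$.

Let $R_k=b^kL$ and $f^k=f_{4bR_k}$. Set $f=f^0$ on $B_L$, and $f=f^{k+1}+\phi_{R_k}(f^k-f^{k+1})$ on $B_{R_{k+1}}\setminus B_{R_k}$. The difference $f^k-f^{k+1}$ is harmonic with mean absolute value $O(R_k)$. On $B_{R_{k+1}}$ it is therefore $O(R_k)$, with gradient $O(1)$. The estimates follow. ∎

## 3. Construction of the flow

For metrics $g=g(t)$ put
$$F=\log\frac{\det g_0}{\det g},\qquad \Lambda=\operatorname{tr}_gg_0 .$$
Along a Kähler–Ricci flow, $\partial_tF=S$. Call a possibly incomplete flow from $g_0$ on $M\times[0,T]$ *admissible* if $g\le g_0$, $S\ge0$, and the $g_0$-averages satisfy $\operatorname{av}_{B_R}F(\cdot,T)=O(R)$.

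Given $T$, we take $L=C(1+T)$ in Lemma 2.2, so that $\pm\theta\le g_0/(4T)$.

**Proposition 3.1.** *For each $T\geq1$ there is an admissible flow with $F(p,T)\le CT$.*

*Proof.* For large $R$ put $\sigma=\phi_R$. On $\{\sigma>0\}$ consider
$$g=g_0-t\theta-dd^c\psi,\qquad \partial_t\psi=w:=R\chi,\qquad \chi:=\sigma^2e^{(F-f)/R},\qquad\psi(0)=0.$$
Rescale coordinate balls of radius $c_R\sigma(x)$ to unit size. In these charts the equation for $\psi/\sigma^2$ is parabolic with uniformly smooth data. So it has a short-time solution with all rescaled derivatives bounded.

Put $\mathcal L=\partial_t-\chi\Delta$. Differentiation gives
$$\mathcal Lw=\chi\operatorname{tr}_g\theta,\qquad \mathcal Lw_t=w_t^2/w+\chi|\partial_tg|^2\ge0,$$
$$\mathcal L\big((2T-t)w+\psi\big)=\chi(n-\Lambda+2T\operatorname{tr}_g\theta)\le\chi(n-\Lambda/2).\tag{3.1}$$
The solution continues while $g$ is uniformly equivalent to $g_0$. Indeed, Krylov–Safonov makes $w/\sigma^2$ Hölder in the rescaled charts, and then the $C^{2,\alpha}$ estimate for the complex Monge–Ampère equation [W] and Schauder theory apply.

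While $\chi\le4\sigma^2$, the function $(2TR+4nt)\sigma^2$ is a supersolution for (3.1), because $|\Delta\sigma^2|\le CR^{-2}\Lambda$. Hence
$$(2T-t)w+\psi\le(2TR+4nt)\sigma^2.\tag{3.2}$$
Since $\psi\ge0$, this gives $\chi\le3\sigma^2$ for $t\le T$. So the bound persists.

From $dd^cw\ge w\,dd^c\log w$ and $dd^c(F-f)=\mathrm{Ric}(g)-\theta$ we obtain
$$\partial_tg\le-\chi\,\mathrm{Ric}(g)+\epsilon_Rg_0,\qquad \epsilon_R=\sup|\chi-1|\,|\theta|_{\rm op}+C/R\le1/T.$$
In $g_0$-normal coordinates diagonalizing $g$, the condition $\mathrm{BK}(g_0)\ge0$ gives $-\mathrm{Ric}_{1\bar1}\le\Delta\big(g_{1\bar1}/(g_0)_{1\bar1}\big)$. Apply the maximum principle to the largest eigenvalue plus $\delta\log\sigma$, and let $\delta\to0$. We get
$$g\le(1+\epsilon_Rt)g_0\le2g_0.$$
Together with $\chi\le3\sigma^2$, this proves existence up to time $T$.

On $B_R$ we have $F\ge-n$, $w\ge R+F-f$ and $\psi\ge t(R-f-n)$. So (3.2) gives $F\le2f+5n$ there. Thus $\chi\to1$ locally uniformly as $R\to\infty$. Since $\theta\to0$ at infinity, $\epsilon_R\to0$. Also $w_t\ge-n\epsilon_R$ initially, and hence for all $t\le T$.

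The local estimates above now apply uniformly to $\psi-Rt$. A subsequence converges smoothly to a solution of $\partial_t\psi=F-f$. This is a Kähler–Ricci flow with $g\le g_0$, $S\ge0$ and $F\le2f+5n$. ∎

For any flow from $g_0$, put $\psi=\int_0^t(F-f)$, so that $g=g_0-t\theta-dd^c\psi$. If the flow is admissible, then $|\Delta_{g_0}\psi|\le2n$ and $\operatorname{av}_{B_R}|\psi|\le CtR$. The mean value inequality at scale $\varrho\le R$ bounds $|\psi|$ on $B_R$ by $C(tR(R/\varrho)^{2n}+\varrho^2)$. Optimizing in $\varrho$ gives, for large $R$,
$$\sup_{B_R}|\psi(\cdot,t)|\le CR^2(t/R)^{1/(n+1)}.\tag{3.3}$$

**Lemma 3.2.** *Admissible flows are unique. Every flow of complete metrics with $\mathrm{BK}\ge0$ from $g_0$ is admissible.*

*Proof.* Let $\psi_1,\psi_2$ be the potentials of two admissible flows. For small $c$, the function $\psi'=cR^2(1-\phi_R)+nt$ is a supersolution of $\partial_t\psi=F-f$. By convexity of $-\log\det$, so is $(1-\epsilon)\psi_1+\epsilon\psi'$. By (3.3) it dominates $\psi_2$ on $\partial B_{bR}$ for large $R$, hence also inside. Letting $R\to\infty$ and then $\epsilon\to0$ gives $\psi_2\le\psi_1$. Symmetry gives equality.

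For a complete flow with $\mathrm{BK}\ge0$, put $u=(2T-t)\psi_t+\psi$. Then $u(0)\le0$ and $u\le2TF$. As in (3.1),
$$(\partial_t-\Delta)u\le n-\Lambda/2\le n-\tfrac n2e^{u/(2nT)}.$$
The cutoffs $\phi$ of Lemma 2.1 for $g(T)$ have uniformly bounded gradient and Laplacian for every $g(t)\ge g(T)$. The maximum principle for $\phi^2u$ gives $u\le C$. Hence $F\le2f+C$. ∎

We thus have one flow on $[0,\infty)$, with $F(p,t)\le C(1+t)$.

Fix $T$, and use the potential $\psi$ belonging to $[0,2T]$. It is convex in $t$, so (3.3) gives $\int_0^T\sup_{B_R}|\psi_t|\,dt=o(R^2)$. Also $\Delta\psi\ge\Lambda/2-n$. Choose a smooth $m(t)$ with $m(0)=0$, $m'\ge n+\sup_{B_{bR}}|\psi_t|$ and $m(T)=o(R^2)$. On $B_{bR}\times[0,T]$, the functions $P^+=m-\psi$ and $P^-=1+2m(T)-m-\psi$ satisfy
$$\begin{gathered}0\le P^+\le o(R^2),\qquad(\partial_t-\Delta)P^+\ge\Lambda/2,\\ 1\le P^-\le o(R^2),\qquad \partial_tP^-\le0,\qquad(\partial_t+\Delta)P^-\le-\Lambda/2.\end{gathered}\tag{3.4}$$
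Put $\kappa=\operatorname{tr}_g\mathrm{Ric}(g_0)\ge0$, so that $(\partial_t-\Delta)F=\kappa$.

**Lemma 3.3.**

*(a) There is a smooth $B\ge0$ on $M\times[0,T]$ with $(\partial_t-\Delta)B\ge0$ and $F\le\delta B+C_\delta$ for every $\delta>0$.*

*(b) Let $0\le Y\le F$ be a lower semicontinuous viscosity supersolution of $\partial_tY=e^{Y-F}(\Delta Y+\kappa)$ on $M\times(0,T)$. Then $Y=F$.*

*Proof.* Let $\Gamma(\beta)$ be $\beta$ or $e^\beta-1$. We claim that a smooth $\beta$ must vanish if
$$0\le\beta\le F,\qquad\partial_t(\Gamma(\beta)\,dV_t)\le\Delta\beta\,dV_t.\tag{3.5}$$
Test against $\zeta=\phi_R^2\sqrt{P^-}$. Since $\zeta_t\le0$ and $\Gamma(\beta)\ge\beta$, we get $\iint\beta(\partial_t+\Delta)\zeta\,dV_t\,dt\ge0$. Concavity of the square root absorbs the cross term in $\Delta\zeta$, so
$$(\partial_t+\Delta)\zeta\le\Big(-\frac{\phi_R^2}{4\sqrt{P^-}}+\frac{C\sqrt{P^-}}{R^2}\Big)\Lambda.$$
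Hence $I(R)=\int_0^T\!\int_{B_R}\beta\Lambda\,dV_t\,dt$ satisfies $I(R)\le o(1)I(bR)$. But $\Lambda\,dV_t\le n\,dV_0$, so $I$ grows at most polynomially. Iteration gives $I=0$, proving the claim.

(a) Let $y_k$ be the minimal nonnegative solution of $(\partial_t-\Delta)y=\phi_{b^k}\kappa$ with $y(0)=0$. Each $y_k$ is bounded, and $y_k\le y_{k+1}\le F$. Since $S\ge0$, the function $F-\lim y_k$ satisfies (3.5) with $\Gamma(\beta)=\beta$. So $y_k\to F$ in $C^\infty_{\rm loc}$. Take $B=\sum(F-y_k)$ along a sparse subsequence.

(b) Solve $y_t=e^{y-F}(\Delta y+\phi_R\kappa)$ with zero initial and boundary data on a smooth bounded domain containing $B_{2bR}$. The barriers $0$ and $F$, with Krylov–Safonov and Schauder estimates, give a smooth solution.

At a positive maximum of $e^{-Ct}(y-Y)-\delta/(T-t)$ we would have $C(y-Y)\le(1-e^{Y-y})y_t$. This is impossible if $C>\sup|y_t|$. So $y\le Y$.

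Let $R\to\infty$ along a subsequence. In the limit, $\beta=F-y$ satisfies $\partial_te^\beta=\Delta\beta+S(e^\beta-1)$, which is (3.5). Thus $F=y\le Y$. ∎

## 4. Positivity

Let $X=T^*M$ and $h(\xi,t)=|\xi|^2_{g(t)}$. Note that $h\ge h_0:=h(\cdot,0)$.

**Proposition 4.1.** *The function $h(\xi,e^{\zeta+\bar\zeta})$ is psh on $X\times\mathbb C$.*

### 4.1. The equation on $X$

In canonical coordinates $(z,\eta)$, define for a Hermitian form $H$
$$Q(H)=\sum_{i,j}\big(H_{\eta_i\bar\eta_j}H_{z_i\bar z_j}-H_{\eta_i\bar z_j}H_{z_i\bar\eta_j}\big).$$
For $H\ge0$ this is the squared $H$-norm of the holomorphic bivector $\Pi=\sum\partial_{\eta_i}\wedge\partial_{z_i}$. Computing in normal coordinates shows that, for any function $u$ on $M$,
$$Q(dd^c(h+u))=\partial_th+\Delta u.\tag{4.1}$$
For $H\ge0$, let $H^v$ be its vertical block and put $H^b(Z)=\inf_\eta H(Z,\eta)$. Then
$$Q(H)=Q(H-H^b)+\operatorname{tr}(H^vH^b)\ge\operatorname{tr}(H^vH^b).\tag{4.2}$$

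Call a lower semicontinuous function on $X\times(0,T)$ a *supersolution* if the following holds. Whenever a smooth $V$ touches it from below and $\epsilon>0$, there is at that point an $H\ge0$ with
$$H\ge dd^cV-\epsilon I,\qquad Q(H)\le V_t+\epsilon.$$
This condition is closed under limits of 2-jets.

### 4.2. Stein structures and costs

For $\lambda>0$, let $J_\lambda$ be the complex structure on $X$ with holomorphic coordinates $z$ and $\eta=\xi+\lambda\partial\varphi$, where $\varphi$ is a local potential of $g_0$. Changing $\varphi$ translates $\eta$ by a closed holomorphic form. So $J_\lambda$, $\Pi$ and $Q$ are well defined. They converge smoothly to the standard ones as $\lambda\to0$.

At the centre of coordinates with $\varphi=|z|^2+O(|z|^4)$, the Levi form of $h_0$ is $|d\eta|^2+\lambda^2|dz|^2$ plus a nonnegative bisectional curvature term. Thus $h_0$ is psh, and $h_0+c\lambda^2\sum_k(1-\phi_{b^k})$ is a strictly psh exhaustion. So $(X,J_\lambda)$ is Stein; compare [T].

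Given $\delta\in(0,1)$, put $\sigma=\phi_R\,\vartheta(h_0/A)$, where $\vartheta$ is a cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. On the relatively compact set $\{\sigma>0\}$ define
$$U=h+\delta B+K\big(C_1R^{-2}P^+-\log\sigma\big),\qquad E=\big(Q(dd^cU)-U_t\big)_+,$$
where $E$ is computed using $J_\lambda$. We choose $K,R,A,1/\lambda\ge1/\delta$, in this order, so that $KR^{-2}P^+\le\delta$ and
$$\log(1+E)+4\log(1/\sigma)\le C\delta(1+U),\tag{4.3}$$
with $C$ independent of $\delta$.

To see that this is possible, first take $\lambda=0$.

* Where $h_0\le A$ and $\phi_R\ge\frac12$, (4.1) and (3.4) give $E=0$, if the fixed constant $C_1$ is large.
* Where $h_0\le A$ and $\phi_R<\frac12$, we have $E\le CKR^{-2}\sigma^{-2}\Lambda\le\sigma^{-2}e^F$ for large $R$. Since $F\le\delta^2B+C_{\delta^2}$, a large $K$ gives (4.3).
* Where $h_0\ge A$, we have $E\le C(\delta,K,R)A^C\sigma^{-4}$ and $U\ge A-K\log\sigma$. So a large $A$ suffices.

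Finally, passing to $J_\lambda$ changes $E$ by $O(\lambda)\sigma^{-4}$, so a small $\lambda$ preserves (4.3).

A *$\delta$-disc* consists of a $J_\lambda$-holomorphic map $f$ from a neighbourhood of the closed unit disc $\bar D$ to $X$, with $\sigma\circ f>0$ on $\partial D$, and a continuous function $\tau:\partial D\to(0,T]$. Its *cost* is $\operatorname{av}_{\partial D}U(f,\tau)$. Its *centre* is $(f(0),\bar\tau)$, where $\bar\tau=\exp\operatorname{av}\log\tau$.

Let $\hat h(\xi,t)$ be the smallest limit of costs of $\delta$-discs, over sequences with $\delta\to0$ and centres tending to $(\xi,t)$. It is lower semicontinuous. Since $U\ge h_0$ and $h_0$ is psh, $\hat h\ge h_0$. Since $U\to h$ locally uniformly, constant discs give $\hat h\le h$.

**Lemma 4.2.** *$\hat h$ is a supersolution.*

*Proof.* Suppose $\hat h-V$ has a strict minimum $0$ at an interior point $x_0$ of a compact neighbourhood $\mathcal K$. On $\delta$-discs centred in $\mathcal K$, consider
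$$\mathcal E=\text{cost}-V(\text{centre}).$$
Along a suitable sequence $\delta\to0$, near-minimizers of $\mathcal E$ have bounded costs and centres tending to $x_0$. Fix a small $\delta$ in this sequence and take a minimizing sequence $(f,\tau)$. Below, $o(1)$ refers to the minimizing sequence.

*Varying time.* Put $\mu=\bar\tau V_t(\text{centre})$. Replace $\tau$ by $\tau e^{-su}$, where $s\geq0$ and $u:\partial D\to[0,1]$ is continuous. This changes $\mathcal E$ by $-s\operatorname{av}u(\tau U_t-\mu)+O(s^2)$, uniformly. Hence
$$\operatorname{av}(\tau U_t-\mu)_+=o(1).\tag{4.4}$$

*Varying the disc.* Embed $(X,J_\lambda)$ properly in a Euclidean space, with a holomorphic retraction $\pi$ of a neighbourhood. By the maximum principle, all the discs lie in one compact set.

Let $Y$ be a holomorphic section of $f^*TX$ with $|Y|\le C\sigma$ on $\partial D$. For complex $s$ in a fixed small disc, $\pi(f+sY)$ is a competitor. Since $|\nabla^kU|\le C_\delta\sigma^{-k}$ for $1\le k\le3$, the function $\mathcal E$ has uniformly bounded third derivatives in $s$. Averaging over small circles in $s$ gives, uniformly in $Y$,
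$$\operatorname{av}dd^cU(Y)\ge dd^cV(Y(0))-o(1).\tag{4.5}$$
By approximation, $Y$ need only be continuous up to $\partial D$.

Every continuous section on $\partial D$ is a uniform limit of sections $z^{-k}Y$ with $Y$ holomorphic and $Y(0)=0$. Thus (4.5) implies $\operatorname{av}\nu=o(1)$, where $\nu\geq0$ is the negative part of the least eigenvalue of $\sigma^2dd^cU$.

Fix $\gamma\in(0,1)$. Choose a smooth Hermitian metric $G$ on $f^*TX|_{\partial D}$ with
$$(\nu+\gamma)\sigma^{-2}I\le G-dd^cU\le(\nu+2\gamma)\sigma^{-2}I.$$
Wiener–Masani factorization [WM] gives a holomorphic frame $Y_a$ of $f^*TX$, continuous on $\bar D$, that is $G$-orthonormal on $\partial D$. There $|Y_a|\le\gamma^{-1/2}\sigma$.

Let $H$ be the form making the $Y_a(0)$ orthonormal. By (4.5), $(1+o(1))H\ge dd^cV$. The coefficients of $\Pi$ in this frame are holomorphic, so
$$\log Q(H)\le\operatorname{av}\log Q(G).$$

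Now $Q(G)\le U_t+E+C_\delta(\nu+\gamma)\sigma^{-4}$. With $\mu'=T+|\mu|$, this and (4.4) give
$$\tau Q(G)+\mu'-\mu\le\mu'(1+E)\sigma^{-4}(1+\varrho),$$
where $\varrho\ge0$ and $\operatorname{av}\varrho\le C_\delta\gamma+o(1)$. Geometric means are superadditive. So (4.3) yields
$$\bar\tau Q(H)+\mu'-\mu\le\mu'\exp\big(C\delta(1+\text{cost})+C_\delta\gamma+o(1)\big).$$
Go far along the minimizing sequence, then let $\gamma\to0$, and then $\delta\to0$. This gives $Q(H)\le V_t(x_0)+\epsilon$, as required. ∎

### 4.3. Proof of Proposition 4.1

Let $\tilde h$ be the lower semicontinuous envelope of $\inf_{c>0}c^{-2}\hat h(c\xi,t)$. This scaling preserves supersolutions, and so do such envelopes. Hence $\tilde h$ is a 2-homogeneous supersolution with $h_0\le\tilde h\le\hat h\le h$.

In a chart, for small $\varsigma\ge0$, put $\tilde h_\varsigma=\tilde h-\varsigma|\xi|^2$ and
$$u_\varsigma(z,t)=\min_{\xi_1,\dots,\xi_m}\Big(\sum_a\tilde h_\varsigma(z,\xi_a,t)-\log\det\sum_a\xi_a\xi_a^*\Big)-n.$$
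By Carathéodory's theorem this is independent of $m>n^2$. It is lower semicontinuous, and $u_\varsigma\to u_0$ locally uniformly.

At a minimizer put $\check h=(\sum\xi_a\xi_a^*)^{-1}$. Scaling the tuple shows that $u_\varsigma=\log\det\check h$. Adding one small vector shows that $\check h\le\tilde h_\varsigma\le h$. Therefore
$$\check h\ge e^{u_\varsigma}(\det g)\,h.\tag{4.6}$$

Let $\varsigma>0$, and suppose $u_\varsigma-\varphi$ has a strict local minimum, with $\varphi$ smooth. In a minimizing tuple at that point, replace each $\xi_a$ by $k$ copies of $\xi_a/\sqrt k$. Call the new minimizing tuple $(\xi_a^0)$. The function $\log\det\sum\xi_a\xi_a^*$ is psh. At $(\xi_a^0)$, its Levi form in a single variable $\xi_a$ is $(1-\check h(\xi_a^0))\check h\ge(1-1/k)\check h$.

Near this configuration, minimize $\sum_a\tilde h(z_a,\xi_a,t_a)-\Phi$, where
$$\Phi=\varphi(z_1,t_1)+\log\det\sum\xi_a\xi_a^*+\sum_a\big(\varsigma|\xi_a|^2-|\xi_a-\xi_a^0|^4-\alpha|z_a-z_1|^2-\alpha|t_a-t_1|^2\big).$$
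As $\alpha\to\infty$, the minimizers converge to the given configuration. The theorem on sums [CIL, Theorem 3.2] gives limiting subjets of $\tilde h$ whose time derivatives sum to $\varphi_t$. The direct sum of their Hessians dominates $D^2\Phi$, up to an arbitrarily small error.

Apply the supersolution property and test on vectors with a common base component $Z$. We get forms $H_a\ge0$ with $\sum Q(H_a)\le\varphi_t+o(1)$ and
$$\sum_aH_a(Z,\eta_a)\ge dd^c\varphi(Z)+(dd^c\log\det)(\eta)+\tfrac\varsigma2|\eta|^2-o(1)|Z|^2.$$
Thus $H_a^v\ge(1-1/k)\check h$ and $\sum H_a^b\ge dd^c\varphi-o(1)$. Use (4.2), (4.6) and $H_a^b\ge0$, and let $\alpha\to\infty$ and then $k\to\infty$. We obtain
$$\varphi_t\ge e^{u_\varsigma}(\det g)\,\Delta\varphi.$$

This viscosity inequality passes to $\varsigma=0$. It says that the globally defined function $Y=u_0+\log\det g_0$, which lies between $0$ and $F$, satisfies the hypothesis of Lemma 3.3(b). So $Y=F$. Then (4.6) gives $\tilde h=\hat h=h$.

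A holomorphic disc over a coordinate chart is a uniform limit of $J_\lambda$-holomorphic discs. So $\hat h=h$ gives $h(f(0),\bar\tau)\le\operatorname{av}h(f,\tau)$ for such discs. Take $\tau=e^{\zeta+\bar\zeta}$ with $\zeta$ holomorphic. Since $T$ is arbitrary, the proposition follows. ∎

## 5. Completeness and strict positivity

Proposition 4.1 says that $TM$, with the metric $g(e^{\zeta+\bar\zeta})$, is Griffiths semipositive over $M\times\mathbb C$. Written out, this gives $\mathrm{BK}(g(t))\ge0$ and Cao's Harnack inequality [C]:
$$\partial_tR_{v\bar v}+|\mathrm{Ric}(v)|^2+R_{v\bar v}/t+2\operatorname{Re}\nabla_ZR_{v\bar v}+R_{Z\bar Zv\bar v}\ge0.$$
Transport $v$ by $\nabla_tv=\frac12\mathrm{Ric}(v)$ along a path with velocity $Z+\bar Z$. This preserves its length, and $\frac d{dt}(tR_{v\bar v})\ge-|Z|^2tR_{v\bar v}$. So, under a unitary identification of the tangent spaces,
$$t_1\mathrm{Ric}(x,t_1)\le e^{Cd_{t_1}(x,y)^2/(t_2-t_1)}\,t_2\mathrm{Ric}(y,t_2),\qquad 0<t_1<t_2.\tag{5.1}$$

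In particular $tS$ is nondecreasing in $t$. Hence $tS(p,t)\log2\le F(p,2t)\le C(1+t)$. Taking $t_2=2t+1+d_t(p,x)^2$ in (5.1) gives
$$tS(x,t)\le C\big(1+t+d_t(p,x)^2\big).\tag{5.2}$$

The shrinking balls lemma [ST, Corollary 3.3] does not require completeness. It says that $\mathrm{Ric}\le a/t$ on $B_R$ implies $B_{g(t)}(p,R-C_n\sqrt{at})\subset B_R$. By (5.2) we may take $a=CR^2$ for $t\le1\le R$. So $B_{g(t)}(p,R/2)\subset B_R$ for $t\le t_*$, with $t_*>0$ independent of $R$. These metrics are therefore complete.

For $t>t_*$, (5.2) and the monotonicity of $tS$ show that $g(t)$ and $g(t_*)$ are uniformly equivalent on each $g(t)$-ball. Thus $g(t)$ is complete.

With Lemma 3.2, this proves Theorem 3 on $\widetilde M$. By uniqueness the flow is invariant under holomorphic isometries, so it descends to $M$. This proves **Theorem 3**. ∎

**Lemma 5.1.** *If $M$ is simply connected, irreducible and nonflat, then $\mathrm{BK}(g(t))>0$ for small $t>0$.*

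*Proof.* Irreducibility is witnessed by finitely many holonomy transformations. So $g(t)$ is irreducible and nonflat for small $t$. It is not Ricci-flat, since $\mathrm{BK}\ge0$. It is not symmetric, since it would then be compact. By Berger's theorem its holonomy is $U(n)$.

Along a Kähler–Ricci flow with $\mathrm{BK}\ge0$, the zero set of $R_{v\bar vw\bar w}$ at a positive time is invariant under parallel transport. This is Gu's application [G] of the Brendle–Schoen strong maximum principle [BS], and the argument is local. If there were a nontrivial zero, averaging over $U(n)$ would give $S\equiv0$, a contradiction. ∎

## 6. Shrinking charts

In §§6–8, $(W^n,g_0)$ is complete, noncompact and simply connected, with $\mathrm{BK}>0$. Let $G$ be its group of holomorphic isometries.

Use $s=F(p,t)$ as the time parameter. Let $A=t\,\mathrm{Ric}(p,t)$ act on $V=T_p^*W$, with eigenvalues $0<a_1\le\dots\le a_n$ and trace $q$. Then $ds=q\,d\log t$. By (5.1), $A$ is a nondecreasing matrix in an evolving unitary frame. In that frame a fixed covector satisfies $d\xi/d\log t=A\xi/2$. Hence its *frequency*
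$$\frac{d\log|\xi|^2}{d\log t}=\frac{\langle A\xi,\xi\rangle}{|\xi|^2}$$
is nondecreasing. The same holds on exterior powers of $V$.

By (5.1), $s\to\infty$ and $g(t)\to0$ locally uniformly as $t\to\infty$. Since $s\le C(1+t)$,
$$\liminf_{s\to\infty}q(s)/s<\infty.\tag{6.1}$$

Write $|\cdot|_s$ for the norms at $p$ at time $s$, and $D_s(\varrho)$ for the corresponding balls in $T_pW$. By (5.2) and Shi's local estimates, the curvature and its derivatives are uniformly bounded on $B_{g(t)}(p,1)$ for large $t$.

By [CT, Lemma 2.1], there are therefore local biholomorphisms $\Phi_s:D_s(r_0)\to W$ with $\Phi_s(0)=p$, $d\Phi_s(0)=\mathrm{id}$, and $\Phi_s^*g$ uniformly equivalent to $|\cdot|_s$. Uniformly short paths, and homotopies through such paths, lift through $\Phi_s$. As $g$ decreases, we obtain holomorphic transition maps
$$T_{s,s'}:D_s(r_1)\to D_{s'}(r_0),\qquad\Phi_{s'}T_{s,s'}=\Phi_s\quad(s'\ge s).$$
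They fix $0$ and are tangent to the identity.

Loops at $p$ of bounded $g_0$-length contract through loops of bounded $g_0$-length, and these become short as $s\to\infty$. So on any fixed $g_0$-ball, for large $s$, lifting defines a holomorphic map $\psi_s$ with $\psi_s(p)=0$ and $\Phi_s\psi_s=\mathrm{id}$. It is injective, and $|\psi_s|_s\to0$.

**Lemma 6.1.** *There are $c_1,c_2,c_3\in(0,1)$ with the following properties.*

*(a) On each compact set, $|\psi_s|_s\le e^{-3c_1s}$ for large $s$.*

*(b) For large $s$ and all $s'\ge s$, $|T_{s,s'}|_{s'}\le e^{-c_2s'}$ on $D_s(e^{-c_1s})$.*

*(c) For large $s$, $a_1(s)\ge c_3q(c_3s)$.*

*Proof.* By (5.1) with $t_2=t_1+1$, and (5.2), we have $cs\le F\le Cs$ on $B_1$ for large $s$.

Let $\zeta$ be a linear function on $T_pW$ with $|\zeta|_s=1$, and put $v=\log|d\zeta|^2_{\Phi_s^*g_0}$. Then $v$ is psh and $v\le C$. By strict positivity, $dd^cv\ge c\,\Phi_s^*g_0$ over $B_2$.

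For $x\in B_1$ choose $\Gamma_x\le0$, supported in $B_{g_0}(x,1)$, with $\Gamma_x=\log d_{g_0}(x,\cdot)^2+O(1)$ near $x$ and $dd^c\Gamma_x\ge-Cg_0$. For a fixed large $C_2$, the function $C_2v+\Gamma_x\circ\Phi_s$ is psh and bounded above. It has a logarithmic pole at $\psi_s(x)$. By the Schwarz lemma it is at most $\log|z-\psi_s(x)|_s^2+C$. Letting $z\to\psi_s(x)$ gives
$$e^{C_2v}g_0\le Cg\quad\text{at }x.$$
Taking determinants shows that $v\le-cs$ on $\psi_s(B_1)$. Thus
$$g\le e^{-cs}g_0,\qquad|\psi_s|_s\le e^{-cs}\qquad\text{on }B_1.\tag{6.2}$$

Liu's three-circle theorem [L1] says that, for $u$ holomorphic on a ball, $\log\sup_{B_R}|u|$ is convex in $\log R$. Apply it to $\zeta\circ\psi_s$ with radii $1,R,R^2$. This gives (a).

Since $g\ge e^{-F}g_0$, we have $\Phi_s(D_s(e^{-Cs}))\subset B_1$. So $|T_{s,s'}|_{s'}\le e^{-cs'}$ on $D_s(e^{-Cs})$. Hadamard's three-circle theorem gives (b).

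For (c), let $\xi$ be a lowest eigencovector at time $s$, and put $s'=cs/2$. By (6.2) and monotonicity of frequency,
$$cs\le\log\frac{|\xi|_s^2}{|\xi|_0^2}\le s'+\frac{s\,a_1(s)}{q(s')}.\qquad∎$$

**Lemma 6.2.** *$G$ is compact and has a fixed point.*

*Proof.* Let $x_1,\dots,x_k\in Gp$ have mutual $g_0$-distances greater than $4$. Let $\Gamma_{x_i}$ be translates of $\Gamma_p$. For large $s$, use the psh weight
$$(nC_2+1)v+n\sum_i\Gamma_{x_i}\circ\Phi_s$$
on $D_s(r_0)$. It is bounded above. Over the unit balls about the $x_i$, its Levi form is at least $c\,\Phi_s^*g_0$, and $v\ge-F-C\ge-Cs$.

Apply Hörmander's estimate to cutoffs about the $x_i$, transplanted by $\psi_s$. It gives holomorphic functions $u_i$ with $u_i(\psi_s(x_l))=\delta_{il}$ and $|u_i|\le e^{Cs}$ on $D_s(r_0/2)$. Here $C$ is independent of $k$.

By Lemma 6.1(a), the Taylor polynomials of the $u_i$, of a degree independent of $k$, take the values $\delta_{il}+o(1)$ at these points. They are therefore linearly independent, which bounds $k$. So $Gp$ is bounded and $G$ is compact.

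Take a compact connected $G$-invariant set $\mathcal K\ni p$, and take $s$ large. Each $\gamma\in G$ lifts to a local isometry $\tilde\gamma$ of $\Phi_s^*g$, defined on a ball of fixed radius, with $\tilde\gamma\psi_s=\psi_s\gamma$ on $\mathcal K$. These lifts preserve the image of Haar measure on the small set $\psi_s(Gp)$. So they fix its Riemannian centre of mass. The image of that point under $\Phi_s$ is fixed by $G$. ∎

From now on $p$ is a fixed point. The lifts $\tilde\gamma$ then fix $0$. Cartan's averaging map $z\mapsto\int_G d\gamma_p^{-1}\tilde\gamma(z)\,d\gamma$ is a coordinate change on a ball of uniform radius. After applying it, we may assume that $\Phi_s$, $\psi_s$ and $T_{s,s'}$ are equivariant for the linear action of $G$ on $T_pW$.

## 7. Equivariant polynomial models

In this section all maps and jets fix $0\in T_pW$, are tangent to the identity, and are $G$-equivariant. The *size* of one at time $j$ is $1$ plus the norm of its coefficients with respect to $|\cdot|_j$.

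**Proposition 7.1.** *Fix $K\ge2$ and a small $\epsilon>0$. There are integers $j_0<j_1<\cdots$ with $j_{k+1}\le(1+3\epsilon)j_k$, polynomial maps $H_j$ of degree at most $K$ and size $e^{o(j)}$, and polynomial automorphisms $P_k$, such that:*

1. *$P_k$ has the same $K$-jet as $H_{j_{k+1}}T_{j_k,j_{k+1}}H_{j_k}^{-1}$;*
2. *$P_k^{\pm1}$ have degree at most $C_K$ and, for large $k$, size at most $e^{C_K\epsilon j_k}$;*
3. *$\liminf_k\deg(P_{k-1}\cdots P_0)/j_k<\infty$.*

*The constant $C_K$ is independent of $\epsilon$.*

The $K$-jets form a unipotent group $\mathcal J$ with Lie algebra $\bigoplus_{m=2}^K(\mathrm{Sym}^mV\otimes V^*)^G$. Call a subgroup *graded* if it is the exponential of a graded subalgebra.

The $s$-derivative of the squared norm on $\mathrm{Sym}^mV\otimes V^*$ is the Hermitian form induced by $A/q$. In an eigenframe of $A$, its eigenvalue on the monomial $z^\alpha\partial_i$ is
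$$(\alpha\cdot a-a_i)/q.\tag{7.1}$$

**Lemma 7.2.** *Let $\mathcal S_j\subset\mathcal H\subset\mathcal J$ be graded. Suppose that, for $s\in[j,j+1]$, every nonzero homogeneous $X\in\operatorname{Lie}\mathcal H$ orthogonal at time $s$ to $\operatorname{Lie}\mathcal S_j$ satisfies $\partial_s\log|X|_s\ge\mu(s)$.*

*Let $\mathcal M$ be a class of nonnegative sequences that contains the constants. Assume it is closed under sums, products, shifts, passage to smaller sequences, and*
$$c_j\longmapsto\sum_{i\ge j}e^{-\int_j^i\mu}\,c_i.$$
*If $T_j\in\mathcal H$ have sizes in $\mathcal M$, then there are $H_j\in\mathcal H$ with sizes in $\mathcal M$ such that $H_{j+1}T_jH_j^{-1}\in\mathcal S_j$.*

*Proof.* Induct on the degree $m$. Let $Y_j$ be the degree-$m$ part of $\log T_j$. Conjugating by $\exp X_j$, with $X_j$ of degree $m$, replaces $Y_j$ by $Y_j+X_{j+1}-X_j$. It leaves lower degrees unchanged.

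Let $\pi_j$ be the projection onto the orthogonal complement of $\operatorname{Lie}\mathcal S_j$ at time $j$. Differentiating the quotient norm gives $|\pi_jX|_j\le e^{-\int_j^{j+1}\mu}|X|_{j+1}$. Therefore
$$X_j=\sum_{i\ge j}\pi_j\cdots\pi_iY_i$$
has size in $\mathcal M$. It solves $X_j=\pi_j(X_{j+1}+Y_j)$, which completes the step. ∎

We now prove Proposition 7.1.

### Step 1. Reduction to jets of automorphisms

Let $\mathcal H\subset\mathcal J$ consist of the jets of polynomial automorphisms $P$. It is generated by the algebraic curves $\lambda\mapsto\lambda^{-1}P(\lambda z)$ through the identity. So it is a connected algebraic subgroup. It is invariant under dilations, and hence graded.

Every element of $\mathcal H$ is the jet of an automorphism of degree at most $d=d(K)$ whose size is polynomially bounded in the size of the jet. To see this, choose finitely many automorphisms whose leading nonlinear terms form a homogeneous basis of $\operatorname{Lie}\mathcal H$. Then match the jet degree by degree with a product of their dilates. The bounds hold for inverses too. They are uniform in time, because all the norms $|\cdot|_j$ are equivariantly isometric.

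Suppose $|\alpha|\ge2$ and $\alpha\cdot a-a_i<a_1$. Then $z^\alpha$ involves only variables $z_l$ with $a_l<a_i$. So if $X$ is a homogeneous equivariant sum of such monomials $z^\alpha\partial_i$, then $\mathrm{id}+X$ is a triangular automorphism, and $X\in\operatorname{Lie}\mathcal H$. By (7.1), the first hypothesis of Lemma 7.2 holds for the pair $\mathcal H\subset\mathcal J$, with $\mu=a_1/(2q)$.

If $q$ is bounded, take $\mathcal M$ to be the bounded sequences. If $q\to\infty$, then $a_1\to\infty$ by Lemma 6.1(c). In that case take $\mathcal M$ to be the sequences bounded by a power of $t_j$, the flow time at $s=j$. This class has the required closure property, because $j\le Ct_j$ and $e^{-\int_j^i\mu}\le C_m(t_j/t_i)^m$ for every $m$.

The jets of $T_{j,j+1}$ have bounded size. After conjugation they therefore lie in $\mathcal H$. In both cases the conjugating maps and the new jets have size $\exp o(\Sigma_j)$, where
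$$\Sigma_j=\int_1^j\big(q^{-1/2}+s^{-1/10}\big)\,ds=O(j).$$

### Step 2. Blocks

Divide time into blocks $[s_k,s_{k+1}]$, with $s_k=\lceil(1+\epsilon)^k\rceil^2$. Choose $\nu$ so that $s_{k-\nu}\le c_3s_k$ for large $k$. Put $L=8d^{\nu+1}/c_3$.

Call a block *fast* if $q$ grows on it by a factor of at least $L$. Call it *good* if neither it nor any of its $\nu$ predecessors is fast. A *run* is a maximal string of good blocks. We start at a sufficiently late block.

By Lemma 6.1(c), $a_1\ge cq$ on good blocks. In Steps 2–5 the constants $c,C$ may depend on $K$ and $\epsilon$.

Suppose $[(l-1)^2,l^2]$ lies in a run. Call the integer $l$ *calm* if
$$q((l+1)^2)\le(1+l^{-1/2})\,q((l-1)^2).$$
Since $A$ is monotone, it then varies by $O(l^{-1/2}q)$ on $[(l-1)^2,(l+1)^2]$. A good block near $s=l^2$ contains only $O(l^{1/2})$ non-calm indices. So their intervals, up to time $s$, have total length $O(s^{3/4})$.

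### Step 3. Nested filtrations

For calm $l$, evaluate the $a_i$ at $s=l^2$ and put
$$\gamma=l^{-1/4},\qquad w_i(l)=\min_{r\ge i}a_r(1+\gamma)^{-r}.$$
These weights are nondecreasing in $i$ and in $l$, and $w_i=a_i+O(\gamma q)$. For calm $l'\ge l$,
$$w_i(l')<w_{r+1}(l)\quad\Longrightarrow\quad a_i(l'^2)<a_{r+1}(l^2)/(1+\gamma).\tag{7.2}$$
Indeed, the minimum defining $w_i(l')$ must then be attained at an index at most $r$.

Call $r$ a *jump* if $w_r<w_{r+1}$. By (7.2), the sum $V_r$ of the eigenspaces for $a_1,\dots,a_r$ then has dimension $r$. It is $G$-invariant.

**Claim.** *For calm $l$ in a run there are nested $G$-invariant subspaces $E_r(l)\subset V$, indexed by the jumps and by $r=n$, with two properties. First, $E_r(l)$ has dimension $r$ and makes an angle $O(l^{-1/4})$ with $V_r$ at time $l^2$. Second, for each $\xi\neq0$, the weight*
$$w_l(\xi)=\min\{w_r(l):\xi\in E_r(l)\}$$
*is nondecreasing in $l$.*

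We construct the subspaces backwards in time, starting from the eigenspaces at the last calm index. For an infinite run, start arbitrarily late and take a diagonal limit.

Let $l'$ be the next calm index after $l$. For a jump $r$ at $l$, let $Z_r$ be the subspace on which $w_{l'}<w_{r+1}(l)$. By (7.2) and the angle bound at $l'$, frequencies on $Z_r$ at time $l'^2$ are at most
$$a_{r+1}/(1+\gamma)+O(l^{-1/2}q)\le(1-\gamma/2)a_{r+1}.$$
By monotonicity this bound also holds at all earlier times.

Let $\xi\in Z_r$ be a unit vector at time $l^2$. Apply variation of constants to $d\xi/d\log t=A\xi/2$ on $[l^2,(l+1)^2]$, an interval of length at least $l/q$ in $\log t$. The component of $\xi$ orthogonal to $V_r$ at time $l^2$ has norm at most
$$e^{-\gamma a_{r+1}l/(4q)}+\frac{Cl^{-1/2}q}{\gamma a_{r+1}}=O(l^{-1/4}).$$
The constant here does not depend on the constant in the angle bound at $l'$.

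Now choose the $E_r$ in decreasing order of $r$, starting with $E_n=V$. Let $V_r'$ be the orthogonal projection of $V_r$ into the subspace chosen last, and put
$$E_r=Z_r\oplus(V_r'\cap Z_r^\perp).$$
These subspaces are nested and invariant, and they satisfy the angle bound. The inclusions $Z_r\subset E_r$ give $w_l\le w_{l'}$. This proves the claim.

For $s\in[(l-1)^2,l^2]$, let $A^\circ(s)$ be the operator that is Hermitian at time $s$, has eigenvalues $w_i(l)$, and has the $E_r(l)$ as its flag of lowest eigenspaces. Monotonicity of frequency on $\bigwedge^rV$ gives
$$\operatorname{tr}_{E_r}A(s)\le\sum_{i\le r}a_i(s)+O(l^{-1/2}q).$$
Summation by parts gives $\operatorname{tr}(AA^\circ)\ge\sum a_iw_i-O(l^{-1/2}q^2)$. Expanding the Hilbert–Schmidt norm, we conclude that
$$\|A-A^\circ\|=O(s^{-1/8}q).\tag{7.3}$$

### Step 4. The second reduction

On a good block $[s_k,s_{k+1}]$ put
$$\beta_k=c_0\big(q(s_k)^{1/2}+q(s_k)s_k^{-1/10}\big),$$
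with $c_0$ so small that $\beta_k\le w_1/2$. For calm $l$ in that block, give $\xi\in V$ the weighted degree $w_l(\xi)-\beta_k$. Extend this to polynomials using a basis adapted to the flag. Define graded subgroups $\mathcal S_j\subset\mathcal H$ as follows.

* If $(l-1)^2\le j<l^2$ with $l$ calm, $\mathcal S_j$ consists of the jets of maps whose pullback does not increase weighted degree. Such maps are triangular automorphisms, and so are their truncations.
* For the other $j$ in good blocks, $\mathcal S_j=\{\mathrm{id}\}$.
* On all other blocks, $\mathcal S_j=\mathcal H$.

In the first case, an excluded monomial satisfies
$$\alpha\cdot w-w_i>(|\alpha|-1)\beta_k\ge\beta_k.$$
By (7.3), we may take $\mu=c(q^{-1/2}+s^{-1/10})-Cs^{-1/8}$ in Lemma 7.2. In the second case we may take $\mu=-C$. In the third case the condition is vacuous, and we use the first formula. Hence
$$\int_j^i\mu\ge c(\Sigma_i-\Sigma_j)-Ci^{7/8}.$$
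Since $\Sigma_i\ge ci^{9/10}$ for large $i$, the sequences bounded by $\exp o(\Sigma_j)$ form a class $\mathcal M$ as in Lemma 7.2.

Combining the two conjugations, we get $H_j$ of size $e^{o(j)}$ such that the jet of $H_{j+1}T_{j,j+1}H_j^{-1}$ lies in $\mathcal S_j$.

On good blocks, use unit steps and take the degree-$K$ truncations of these jets as the models $P_k$. Cross each other block in a single step, using the realization of degree at most $d$ from Step 1. The jet of $T_{j,j'}$ has size at most $C_Ke^{(j'-j)/2}$. So properties 1 and 2 hold.

### Step 5. The degree count

Let $P$ be the composition of the models from the start $s_a$ of a run up to a given time in it. Consider the bound
$$\deg(\xi\circ P)\le\Theta\,(w_l(\xi)-\beta_k)\qquad\text{for all }\xi\in V\setminus0.$$
It holds initially with $\Theta=4/a_1(s_a)$. Each model preserves it. By the Claim, so does passage to the next calm $l$ in the same block.

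Passing to the next block multiplies $\Theta$ by at most $1+C|\beta_{k+1}-\beta_k|/q(s_k)$. On blocks that are not fast,
$$|\beta_{k+1}-\beta_k|/q(s_k)\le C\big(q(s_k)^{-1/2}-q(s_{k+1})^{-1/2}+s_k^{-1/10}\big),$$
which is summable. Since we start late, the product of all these factors is at most $2$. So the part $[s_a,s_b]$ of a run contributes degree at most
$$\frac{8q(s_b)}{a_1(s_a)}\le\frac8{c_3}\,\frac{q(s_b)}{q(s_{a-\nu})}.$$

The intervals $[s_{a-\nu},s_b]$ of different runs are disjoint and contain no fast block. Apart from a fixed initial contribution, each fast block accounts for at most one new run and at most $\nu+1$ blocks that are not good. Their extra cost is a factor of at most $8d^{\nu+1}/c_3=L$, and $q$ grows by at least this factor on the fast block.

Thus the composition of all models up to time $s_k$ has degree at most $Cq(s_k)$. Since $q$ is monotone and $s_{k+1}/s_k$ is bounded, (6.1) gives property 3. ∎

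## 8. The biholomorphism

**Proposition 8.1.** *There is a $G$-equivariant biholomorphism $W\to T_pW$.*

*Proof.* Apply Proposition 7.1 with $Kc_2\ge5$, and then with $\epsilon$ small in terms of $K$ and $c_2$. All times below belong to $\{j_k\}$. Let $P_{j,i}$ be the composition of the models from time $j$ to time $i$.

Fix a large $j$ and $z\in D_j(e^{-c_1j})$. For $i\ge j$ put $y_i=H_iT_{j,i}z$. By Lemma 6.1(b), $|y_i|_i\le2e^{-c_2i}$.

For consecutive times $i<i'$, the map $P_{i,i'}^{-1}H_{i'}T_{i,i'}-H_i$ vanishes to order $K+1$. It is bounded by $e^{C_K\epsilon i}$ on $D_i(r_1)$. Hence
$$|P_{i,i'}^{-1}y_{i'}-y_i|_i\le e^{-5i}.$$
On $D_i(e^{-c_2i/2})$ the map $P_{i,i'}^{-1}$ is $2$-Lipschitz for $|\cdot|_i$. So it is $e^{2(i'-i)}$-Lipschitz from $|\cdot|_{i'}$ to $|\cdot|_i$.

Backward induction from any later time $m$ keeps all points in these balls and gives $|P_{i,m}^{-1}y_m-y_i|_i\le2e^{-5i}$. Replacing $m$ by a later time changes $P_{j,m}^{-1}y_m$ by at most $2e^{-3m}$. Thus
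$$\Xi_j=\lim_mP_{j,m}^{-1}H_mT_{j,m}$$
exists uniformly on $D_j(e^{-c_1j})$, and $|\Xi_j-H_j|_j\le2e^{-5j}$. In particular $\Xi_j-\mathrm{id}=o(e^{-c_1j})$. So the image of $\Xi_j$ contains $D_j(e^{-2c_1j})$.

Write $\mathbf P_j=P_{j_0,j}$. By Lemma 6.1(a), the limit
$$\Psi=\lim_m\mathbf P_m^{-1}H_m\psi_m$$
exists locally uniformly on $W$. It is equivariant, and $d\Psi_p=\mathrm{id}$. The approximating maps are eventually injective on each compact set, so $\Psi$ is injective by Hurwitz's theorem. Also $\mathbf P_j\Psi\Phi_j=\Xi_j$.

Put $\Omega=\Psi(W)$. We have shown:

* on each compact subset of $\Omega$, $|\mathbf P_j|_j\le4e^{-3c_1j}$ for large $j$;
* $\{|\mathbf P_j|_j<e^{-2c_1j}\}\subset\Omega$ for large $j$.

Along a subsequence, $\deg\mathbf P_j\le C_3j$. Fix a norm on $T_pW$, and suppose the closed ball of radius $R$ about $0$ lies in $\Omega$. By Bernstein's inequality, $|\mathbf P_j|_j\le4e^{-5c_1j/2}$ on the ball of radius $Re^{c_1/(2C_3)}$, for large $j$ in the subsequence. So this larger ball also lies in $\Omega$. The enlargement factor is independent of $R$, and therefore $\Omega=T_pW$. ∎

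**Proof of Theorem 1.** Consider a nonflat noncompact irreducible factor of $\widetilde M$. By Theorem 3 and Lemma 5.1, it has a complete metric with $\mathrm{BK}>0$ that is invariant under all its original holomorphic isometries. Proposition 8.1 linearizes these isometries.

Use the same linearization on holomorphically isometric factors. A holomorphic isometry of $W$ permutes the de Rham factors. So the product map $W\to\mathbb C^m$ makes it unitary.

The deck group preserves the splitting $\mathbb C^k\times N\times\mathbb C^m$. It acts freely and properly on the invariant totally geodesic submanifold $\mathbb C^k\times N\times\{0\}$. So $M$ is the associated flat unitary bundle over the quotient of that submanifold.

The holomorphic isometries of $N$ lie in a maximal compact subgroup of $\operatorname{Aut}N$, which preserves a symmetric Kähler metric. The product of this metric with the flat metrics descends to a complete locally symmetric metric on $M$ of nonnegative sectional curvature. The converse implication is immediate. ∎

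**Proof of Corollary 2.** Part 1 is contained in Theorem 1. If $\mathrm{Ric}>0$ somewhere, then $k=0$, so $\pi_1(M)$ acts freely on $N$. Every automorphism of $N$ has a fixed point by the holomorphic Lefschetz formula, so $\pi_1(M)=1$. If $\mathrm{BK}>0$ somewhere, there is only one de Rham factor. This proves part 2. Part 3 follows from the Cheeger–Gromoll soul and splitting theorems, applied to the locally symmetric metric. ∎
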